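\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\1{{\mathbf 1}}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\F{\mathcal F}
\def\sE{\mathcal E}
\def\sX{\mathcal X}
\def\ee{\varepsilon}
\def\om{\omega}
\def\diam{\operatorname{diam}}

\begin{document}

\title[Green functions of diffusions with jumps]{Green function estimates for diffusions with jumps in arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two-sided Green function estimates are established in every open subset of a metric measure space for symmetric diffusions with jumps of lower order. The constants do not depend on the open set. The Green function is comparable to the sum of a one-jump integral and the mutual energy, for the Green function of the diffusion part, of two measures built from local mean exit times. We also obtain a recursive two-sided estimate for these exit times, and a uniform and scale invariant boundary Harnack principle in which harmonic functions are compared with those of the diffusion part. The results apply to divergence form operators with measurable coefficients and to diffusions with jumps on fractals. For stable-like jumps, the diffusion part and the order of the jumps determine the Green function of a bounded open set up to a power of a logarithm. This logarithm cannot be removed, even for $\Delta+a\Delta^{\alpha/2}$.
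\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Let $X$ be a Markov process whose generator is the sum of a diffusion operator and a non-local operator of lower order. The basic example is $\Delta+\Delta^{\alpha/2}$ on $\R^n$ with $\alpha\in(0,2)$. Given an open set $D$, one would like to know the size of the Green function $G_D(x,y)$, and the decay of non-negative harmonic functions that vanish on a part of $D^c$. The usual tool for both questions is the boundary Harnack principle (BHP), which says that the ratio of two such functions is locally comparable to a constant. The BHP is called scale invariant if its constant does not depend on the scale, and uniform if it does not depend on $D$ either.

For diffusions, the scale invariant BHP and the Green function estimates that come with it require some geometry, such as uniformity or inner uniformity of the domain; see \cite{Ai, GSC}. For pure jump processes no geometry is needed. The uniform BHP was proved by Bogdan, Kulczycki and Kwa\'snicki \cite{BKK} for $\Delta^{\alpha/2}$, and by Cao and Chen \cite{CC} for a large class of non-local operators on metric measure spaces. Its connection with Green function estimates is studied by Hansen \cite{H}.

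Much less is known when both components are present. Chen, Kim, Song and Vondra\v{c}ek \cite{CKSV1, CKSV2} obtained sharp Green function estimates and the scale invariant BHP for $\Delta+\Delta^{\alpha/2}$ in $C^{1,1}$ open sets. Other operators in such sets are treated in \cite{KSV, CW1}. Wang \cite{W} obtained Dirichlet heat kernel estimates in Lipschitz open sets for isotropic L\'evy processes with a Gaussian component. Chen and Wang \cite{CW2} found that the scale invariant BHP fails for $\Delta+\Delta^{\alpha/2}$ already in narrow circular cones.

In arbitrary open sets, a non-scale invariant BHP was proved by Bogdan, Kumagai and Kwa\'snicki \cite{BKK2}. Chen and Wang \cite{CW3} recently proved it under weaker assumptions, which allow measurable coefficients and fractal state spaces. Their key step is an estimate of the Green function for points at distance of order $R$, with constants depending on $R$. They point to Green function and Dirichlet heat kernel estimates in open subsets of metric measure spaces as a possible application. By \cite{CW2}, however, the constant in this BHP cannot in general stay bounded as $R\to0$.

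The goal of this paper is to obtain sharp Green function estimates for symmetric diffusions with jumps in all open sets and at all scales. We also give a form of the BHP that is uniform and scale invariant for these processes.

\subsection{Main results}

Let $(\sX,d)$ be a separable metric space in which all balls are relatively compact, and let $m$ be a Radon measure with full support. Write $V(x,r):=m(B(x,r))$. Let $\phi_c$ and $\phi_j$ be increasing homeomorphisms of $[0,\infty)$ with $\phi_c\le\phi_j$ on $[0,1]$, $\phi_c\ge\phi_j$ on $[1,\infty)$ and $\phi_c(1)=1$. Set
$$
\phi:=\phi_c\wedge\phi_j,\qquad \ee(r):=\phi_c(r)/\phi_j(r),\qquad \Psi(x,r):=V(x,r)\phi_j(r).
$$
Let $(\sE^c,\F)$ be a strongly local regular symmetric Dirichlet form on $L^2(\sX;m)$. We consider a regular Dirichlet form $\sE=\sE^c+\sE^j$ with domain $\F$, where
$$
\sE^j(f,g):=\frac12\iint (f(x)-f(y))(g(x)-g(y))J(x,y)\,m(dx)\,m(dy)
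$$
and $J$ is symmetric and measurable. Let $X$ be the Hunt process of $(\sE,\F)$ and $Y$ the diffusion of $(\sE^c,\F)$. For an open set $U$, let $\tau_U:=\inf\{t\ge0:X_t\notin U\}$, and let $G_U$ be the Green function of $X$ in $U$, extended by zero off $U\times U$. The corresponding objects for $Y$ carry a superscript $c$, as in $\tau^c_U$ and $G^c_U$.

We assume throughout that the following hold with constants $c_0\ge1$ and $0<\gamma\le\gamma'$.

\begin{enumerate}
\item[{\bf (A1)}] If $F$ is $\phi_c$, $\phi_j$ or $V(x,\cdot)$ for some $x\in\sX$, then
$$
c_0^{-1}(R/r)^{\gamma}\le F(R)/F(r)\le c_0(R/r)^{\gamma'}\quad\hbox{for }0<r\le R .
$$

\item[{\bf (A2)}] We have $c_0^{-1}\le J(x,y)\Psi(x,d(x,y))\le c_0$ for $x\ne y$. The jumps are of lower order, in the sense that
\begin{equation}\label{e:gap}
\ee(s)\le c_0(s/r)^\gamma\ee(r)\quad\hbox{for }0<s\le r\le1 .
\end{equation}

\item[{\bf (A3)}] The processes $X$ and $Y$ can start from every point and have jointly continuous transition densities $p$ and $p^c$. For all $x,y\in\sX$ and $t,r>0$,
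\begin{equation}\label{e:hk}
p(t,x,y)\le\frac{c_0}{V(x,\phi^{-1}(t)\vee d(x,y))},\qquad
\P_x(\tau_{B(x,r)}\le t)\le\frac{c_0t}{\phi(r)} .
\end{equation}
The same bounds hold for $Y$ with $\phi_c$ in place of $\phi$. Moreover,
\begin{equation}\label{e:nl}
p^c(t,x,y)\ge \frac{c_0^{-1}}{V(x,\phi_c^{-1}(t))}\quad\hbox{if }c_0\,d(x,y)\le \phi_c^{-1}(t).
\end{equation}
\end{enumerate}

Assumption (A3) holds if $Y$ has two-sided (sub-)Gaussian heat kernel estimates and $X$ satisfies the condition ${\rm HK}(\phi_c,\phi_j)$ of Chen, Kumagai and Wang \cite{CKW}. Concrete cases are listed in Section \ref{S:6}.

Let $D\subset\sX$ be open and write $D_r(x):=D\cap B(x,r)$. For $x\in D$ define
\begin{equation}\label{e:mu}
e_x(r):=\E_x\big[\tau_{D_r(x)}\big],\qquad
\mu_x(dz):=\delta_x(dz)+e_x(d(x,z))\,J(x,z)\,\1_D(z)\,m(dz),
\end{equation}
where $\delta_x$ is the unit mass at $x$.

Fix a number $L\ge1$. The notation $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $c_0,\gamma,\gamma'$ and $L$, and $a\asymp b$ means $a\lesssim b\lesssim a$. In particular, \emph{these constants never depend on $D$}. The following is the main result of this paper.

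\begin{thm}\label{T1}
For every open set $D\subset\sX$ and all distinct $x,y\in D$,
\begin{equation}\label{e:main}
G_D(x,y)\asymp\iint G^c_{D_L(x)}(z,w)\,\mu_x(dz)\,\mu_y(dw)
+\int_{d(x,y)}^\infty\frac{e_x(r)\,e_y(r)}{V(x,r)\phi_j(r)}\,\frac{dr}r .
\end{equation}
In particular, if $\diam D<L$, then $D_L(x)=D$ and $G_D\gtrsim G^c_D$.
\end{thm}

The process $X$ enters the right side of \eqref{e:main} only through the one-point functions $e_x$ and $e_y$. The next theorem estimates $e_x(r)$ in terms of the diffusion and of the values $e_x(s)$ with $s<r$.

\begin{thm}\label{T2}
For every open set $D\subset \sX$, $x\in D$ and $r\in(0,L]$,
\begin{equation}\label{e:vol}
e_x(r)\asymp\E_x\big[\tau^c_{D_r(x)}\big]+\int_{D_r(x)}e_x(d(x,z))\,J(x,z)\,\E_z\big[\tau^c_{D_r(x)}\big]\,m(dz).
\end{equation}
\end{thm}

For a bounded open set $U$, put $H_Uf(x):=\E_xf(X_{\tau_U})$ and $H^c_Uf(x):=\E_xf(Y_{\tau^c_U})$. Both functions are equal to $f$ off $U$. A Borel function $f:\sX\to[0,\infty]$ is \emph{regular harmonic} in $U$ for $X$ if $f=H_Uf$, and for $Y$ if $f=H^c_Uf$. We write $\nu(f):=\int f\,d\nu$ and
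$$
\Lambda_{z,R}(f):=\int_{\sX}\frac{f(w)}{\Psi(z,R\vee d(z,w))}\,m(dw).
$$

\begin{thm}\label{T3}
Let $D\subset \sX$ be open, $z\in\sX$ and $R\in(0,1]$. Suppose that $f\ge0$ is regular harmonic for $X$ in $D_R(z)$ and vanishes on $B(z,R)\setminus D$. Let $h:=H^c_{D_{R/2}(z)}(f\1_{D_R(z)})$. Then
\begin{equation}\label{e:bhp}
f(x)\asymp\mu_x(h)+e_x(R)\,\Lambda_{z,R}(f)\quad\hbox{for }x\in D_{R/4}(z).
\end{equation}
Moreover, $\mu_x(h)\lesssim\ee(R)^{-1}e_x(R)\Lambda_{z,R}(f)$ for such $x$.
\end{thm}

For stable-like jumps, $X$ can be eliminated from \eqref{e:main} at the cost of a logarithm. Suppose $\phi_c(r)=r^\beta$ and $\phi_j(r)=r^\alpha$ with $0<\alpha<\beta$. Let $\theta:=(1+\beta/\alpha)/2$ and $d_D(x):=d(x,D^c)$. For $r\le d_D(x)\wedge\frac12$ set $\bar e_x(r):=r^\beta$. For $d_D(x)<r\le\frac12$ set
\begin{equation}\label{e:rec}
\bar e_x(r):=\E_x\big[\tau^c_{D_r(x)}\big]+\int_{B(x,r^\theta)}\frac{\bar e_x(d(x,z))}{\Psi(x,d(x,z))}\,\E_z\big[\tau^c_{D_r(x)}\big]\,m(dz).
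\end{equation}
This recursion has finite depth because $\theta>1$. For $r>\frac12$ set $\bar e_x(r):=\bar e_x(\frac12)$. Let $\bar G_D(x,y)$ be the right side of \eqref{e:main}, computed with $\bar e$ in place of $e$ and with $1/\Psi(x,d(x,z))$ in place of $J(x,z)$. It depends only on $Y$, $D$ and $\alpha$.

\begin{cor}\label{C1}
In this setting there are constants $C,\kappa>0$ such that, for every open set $D$ with $\diam D<L$ and all distinct $x,y\in D$,
$$
C^{-1}\big(\ell(x)\ell(y)\big)^{-\kappa}\le\frac{G_D(x,y)}{\bar G_D(x,y)}\le C\big(\ell(x)\ell(y)\big)^{\kappa},
\qquad\hbox{where }\ \ell(x):=\log\Big(3+\frac1{d_D(x)}\Big).
$$
\end{cor}

\begin{remark}
\begin{enumerate}
\item[(i)] In Theorems \ref{T1}--\ref{T3} the set $D$ need not be bounded, connected or fat, and no regularity or capacity density condition is imposed on its boundary. The processes may be recurrent, in which case both sides of \eqref{e:main} can be infinite.

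\item[(ii)] The first term in \eqref{e:main} accounts for paths that jump near $x$, cover the distance $d(x,y)$ by diffusion, and jump near $y$. The second accounts for paths with a jump of size at least of order $d(x,y)$. The measures $\mu_x$ and $\mu_y$ cannot be replaced by point masses; see Example \ref{E:3}.

\item[(iii)] Theorem \ref{T3} gives $f(x)g(y)\lesssim\ee(R)^{-2}f(y)g(x)$ on $D_{R/4}(z)$ for any two functions $f,g$ as in that theorem. For the processes considered here, this is the BHP of \cite{BKK2, CW3} with an explicit constant. Estimate \eqref{e:bhp} shows that any failure of the scale invariant BHP comes from the term $\mu_x(h)$.

\item[(iv)] Proposition \ref{P:6} gives a bounded open set in which the Green functions of $\Delta+\Delta^{\alpha/2}$ and $\Delta+a\Delta^{\alpha/2}$ differ by at least a positive power of $\ell(x)$. Thus Corollary \ref{C1} is sharp up to the value of $\kappa$. For the same reason, the exit times of $X$ in \eqref{e:main} cannot in general be replaced by those of $Y$.

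\item[(v)] We use symmetry and \eqref{e:gap}, neither of which is required in \cite{CW3}. We do not obtain Dirichlet heat kernel estimates.
\end{enumerate}
\end{remark}

\subsection{Idea of our approach}

The three theorems follow from Proposition \ref{P:3}. It says that, on non-negative harmonic functions $h$ of the diffusion, the exit distribution of $X$ from $D_\rho(x)$ is comparable to $\mu_x$. To prove it, we write $H_{D_\rho(x)}h(x)-h(x)$ as a sum of terms $-\sE^j(w,h)$, one for each dyadic scale $r\le \rho$. Here $w$ is the difference of the Green functions of $X$ in $D_r(x)$ and $D_{r/2}(x)$.

Perturbation arguments are standard in smooth and Lipschitz sets (see, e.g., \cite{GR, CKSV1}), where they rest on pointwise bounds for the unperturbed Green function. No such bounds are available here. Instead we split $-\sE^j(w,h)$ into three parts. Jumps of size at least $\eta r$ produce a positive gain term and a negative loss term. The gain terms add up to $\mu_x(h)-h(x)$, up to constants. Jumps of size less than $\eta r$ are estimated by a Caccioppoli inequality, and together they contribute at most $C\eta^\gamma$ times the total gain. The loss terms are controlled by a level set argument of the kind introduced by Cranston and McConnell \cite{CM}. None of these steps uses the shape of $D$. As in \cite{CW3}, we also need the exit distribution estimate of Cao and Chen \cite{CC}.

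Section \ref{S:2} contains preliminary estimates, and Section \ref{S:3} the comparison just described. Theorems \ref{T1} and \ref{T2} and Corollary \ref{C1} are proved in Section \ref{S:4}, and Theorem \ref{T3} in Section \ref{S:5}. Examples are given in Section \ref{S:6}.

\section{Exit distribution and energy estimates}\label{S:2}

Put $R_0:=20L$. On $(0,R_0]$ we have $\phi\asymp\phi_c$ and $\ee\lesssim1$, and \eqref{e:gap} holds there with a larger constant. We write $\sE(f):=\sE(f,f)$, and we denote by $\sE^j_r$ the part of $\sE^j$ that comes from $\{d(x,y)<r\}$. Let $\F_U$ be the closure of $\F\cap C_c(U)$ with respect to $\sE^c+\|\cdot\|_2^2$. The symbol $\lesssim_K$ indicates that the constant also depends on $K$.

\begin{lem}\label{L:1}
For $x\in\sX$, $r>0$ and $K\ge1$,
\begin{gather}
\int_{B(x,r)^c}J(x,y)\,m(dy)\lesssim\frac1{\phi_j(r)},\label{e:tail}\\
\phi(r)\lesssim\E_x\tau_{B(x,r)}\le\sup_z\E_z\tau_{B(x,r)}\lesssim\phi(r),\label{e:exit}\\
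G_{B(x,Kr)}(z,y)\lesssim_K\phi(r)/V(x,r)\quad\hbox{if }d(z,y)\ge r/2.\label{e:green}
\end{gather}
Estimate \eqref{e:exit} also holds for $Y$, with $\phi_c$ in place of $\phi$. If $r\le R_0$, then
\begin{gather}
\sE^j_r(f)\lesssim\ee(r)\sE^c(f)\quad\hbox{for }f\in\F,\label{e:small}\\
\|f\|_1^2\lesssim V(x,r)\phi_c(r)\sE^c(f)\quad\hbox{and}\quad\sE^j(f)\lesssim\ee(r)\sE^c(f)\quad\hbox{for }f\in\F_{B(x,r)}.\label{e:loc}
\end{gather}
\end{lem}

\begin{proof}
Summation over dyadic annuli gives \eqref{e:tail}. The lower bound in \eqref{e:exit} follows from the second inequality in \eqref{e:hk}. By the first one and (A1), $\sup_z\P_z(\tau_{B(x,r)}>\phi(Cr))\le1/2$ for large $C$, and the Markov property gives the upper bound. With $B=B(x,Kr)$ and $t=\phi(r)$,
$$
G_B(z,y)\le\int_0^tp(s,z,y)\,ds+\E_z[\tau_B]\,\sup_wp(t,y,w),
$$
which gives \eqref{e:green}.

Let $s>0$ and $t=\phi_c(c_0s)$. By \eqref{e:nl}, $J(z,w)\lesssim\ee(s)\,t^{-1}p^c(t,z,w)$ when $s/2\le d(z,w)<s$. Also
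$$
\frac1{2t}\iint(f(z)-f(w))^2p^c(t,z,w)\,m(dz)\,m(dw)\le\sE^c(f).
$$
Summing over $s=2^{-k}r$ and using \eqref{e:gap}, we get \eqref{e:small}. Finally, by \eqref{e:exit} for $Y$, the operator $G^c_{B(x,r)}$ has norm at most $C\phi_c(r)$ on $L^2$. Hence $\|f\|_2^2\lesssim\phi_c(r)\sE^c(f)$ for $f\in\F_{B(x,r)}$. Together with the Cauchy--Schwarz inequality, \eqref{e:tail} and \eqref{e:small}, this gives \eqref{e:loc}.
\end{proof}

By \eqref{e:tail} and \eqref{e:small}, the norms that $\sE$ and $\sE^c$ define on $\F$ are equivalent. So $X$ and $Y$ have the same polar sets and the same quasi-continuous functions. Elements of $\F$ are always taken quasi-continuous, and $\F_U$ consists of those that vanish off $U$ except on a polar set. For a kernel $G$ and measures $\nu,\nu'$ we write
$$
G\nu:=\int G(\cdot,w)\,\nu(dw),\qquad G(\nu,\nu'):=\iint G\,d\nu\,d\nu',\qquad\|\nu\|_U:=G_U(\nu,\nu)^{1/2}.
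$$
We use the following standard facts for bounded open sets $U\subset U'$, and their analogues for $Y$; see \cite[Sections 2.2 and 4.1--4.6]{FOT}.
\begin{enumerate}
\item[(F1)] If $f\in\F$ is bounded, then $H_Uf\in\F$, $f-H_Uf\in\F_U$, and $\sE(H_Uf,u)=0$ for all $u\in\F_U$.
\item[(F2)] A finite measure $\nu$ on $U$ satisfies $\|\nu\|_U<\infty$ if and only if it is an $\sE$-bounded functional on $\F\cap C_c(U)$. In that case $G_U\nu\in\F_U$, and $\sE(G_U\nu,u)=\nu(u)$ for all $u\in\F_U$.
\item[(F3)] $G_{U'}(\cdot,w)=G_U(\cdot,w)+H_U[G_{U'}(\cdot,w)]$ for every $w$ outside a polar subset of $\partial U$.
\end{enumerate}

\begin{lem}\label{L:2}
Let $U\subset B(x,r)$ be open, with $r\le R_0$. If $\|\nu\|_U$ and $\|\nu'\|_U$ are finite, then
$$
|G_U(\nu,\nu')-G^c_U(\nu,\nu')|\lesssim\ee(r)\,\|\nu\|_U\|\nu'\|_U .
$$
\end{lem}

\begin{proof}
By \eqref{e:loc}, $\sE\asymp\sE^c$ on $\F_U$. So $u:=G_U\nu$ and $v:=G^c_U\nu'$ satisfy $\sE^c(u)\le\|\nu\|_U^2$ and $\sE^c(v)\lesssim\|\nu'\|_U^2$. By (F2), $G^c_U(\nu,\nu')=\sE(u,v)$ and $G_U(\nu,\nu')=\sE^c(u,v)$. The difference is $\sE^j(u,v)$, and \eqref{e:loc} applies.
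\end{proof}

From now on $D$ is an arbitrary open set. For $x\in D$ and $r>0$ let
$$
\om_x^r(A):=\P_x\big(X_{\tau_{D_r(x)}}\in A\cap D\big).
$$
This measure charges no polar set. By the L\'evy system formula,
\begin{equation}\label{e:iw}
\om^r_x(dz)\asymp e_x(r)J(x,z)\,m(dz)\quad\hbox{on }D\setminus B(x,2r).
\end{equation}
The first inequality of the next lemma is due to Cao and Chen \cite[Proposition 3.1]{CC}. We include a short variant of their proof.

\begin{lem}\label{L:3}
For $x\in D$ and $r>0$,
\begin{equation}\label{e:ed}
\om^r_x(D)\lesssim e_x(r)/\phi(r)\qquad\hbox{and}\qquad e_x(2r)\lesssim e_x(r).
\end{equation}
If $K\ge1$ and $U\subset D_{Kr}(x)$ is open, then
\begin{equation}\label{e:en}
\sup G_U\om^r_x\lesssim_K\frac{e_x(r)}{V(x,r)}\qquad\hbox{and}\qquad\|\om^r_x\|_U^2\lesssim_K\frac{e_x(r)^2}{V(x,r)\phi(r)} .
\end{equation}
\end{lem}

\begin{proof}
Let $\tau=\tau_{D_r(x)}$ and $\lambda=A/\phi(r)$, where $A$ is a large constant. Put
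$$
F(z):=\P_z(X_\tau\in D)-\lambda\E_z\tau .
$$
Then $F\le1$ on $\sX$ and $F=0$ off $D$. Let $b=2^{\gamma'+1}$ and $B_n=B(x,(1+2^{-n})r/2)$. We show by induction that $F\le b^{-n}$ on $B_n$. If this holds up to the index $n$, then
$$
F\le b^{-n}\1_D+\sum_{i=1}^nb^{1-i}\1_{B_i^c}.
$$
Let $z\in D\cap B_{n+1}$, $s=2^{-n-3}r$ and $\sigma=\tau_{D_s(z)}$. For $i\le n$ the distance from $B(z,s)$ to $B_i^c$ is at least $2^{-i-3}r$. So $\P_z(X_\sigma\in B_i^c)\lesssim2^{\gamma' i}\E_z\sigma/\phi(r)$ by \eqref{e:tail}. For every $t>0$,
$$
\P_z(X_\sigma\in D)\le\P_z(\tau_{B(z,s)}\le t)+\P_z(\sigma>t)\le C2^{\gamma' n}t/\phi(r)+\E_z\sigma/t .
$$
Taking $t=2b^{-n}/\lambda$, we obtain
$$
F(z)=\E_zF(X_\sigma)-\lambda\E_z\sigma\le\frac{2C}Ab^{-n}+\Big(C'-\frac A2\Big)\frac{\E_z\sigma}{\phi(r)}\le b^{-n-1}
$$
if $A$ is large. Hence $F(x)\le0$, which is the first inequality in \eqref{e:ed}. The second follows, because $e_x(2r)\le e_x(r)+C\phi(r)\om^r_x(D)$.

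For \eqref{e:en} we may take $U=D_{Kr}(x)$. Let $g=G_U(x,\cdot)$. If $d(x,y)\ge r$, then $g(y)=\int G_U(z,y)\,\om_x^{r/4}(dz)$. We use \eqref{e:green} and \eqref{e:ed} on $B(x,r/2)$, and \eqref{e:iw} on its complement. This gives
$$
g(y)\lesssim_K\frac{e_x(r)}{\phi(r)}\,\frac{\phi(r)}{V(x,r)}+\frac{e_x(r)}{\Psi(x,r)}\,\E_y\tau_U\lesssim_K\frac{e_x(r)}{V(x,r)} .
$$
Now $G_U\om^r_x\le g$ everywhere. On $D_r(x)$ we have $G_U\om^r_x=H_{D_r(x)}g$, by (F3) and symmetry. This proves the first bound in \eqref{e:en}. Integrating it against $\om^r_x$ gives the second.
\end{proof}

The doubling property of $e_x$ in \eqref{e:ed} will be used without further mention.

\begin{lem}\label{L:4}
Let $z\in\sX$ and $r>0$, and let $f\ge0$ be a Borel function.
\begin{enumerate}
\item[\rm(i)] Suppose that $f$ is bounded and vanishes on $B(z,r)\setminus D$. If $f$ is regular harmonic in $D_r(z)$ for $Y$, then $f(z)\lesssim V(z,r)^{-1}\int_{B(z,r)}f\,dm$. If $f$ is regular harmonic in $D_r(z)$ for $X$, then $f(z)\lesssim\phi_j(r)\Lambda_{z,r}(f)$.
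\item[\rm(ii)] If $f$ is regular harmonic for $X$ in an open set $U\subset B(z,r)$, then $f(x)\gtrsim\E_x[\tau_U]\,\Lambda_{z,r}(f)$ for $x\in U$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider first $X$. Let $M(s)=\sup_{B(z,s)}f$. Suppose $s+2\delta\le r$ and $w\in D_s(z)$, and let $\sigma=\tau_{D_\delta(w)}$. For $t=\phi(\delta)/(2c_0)$ we have $\P_w(\tau_{B(w,\delta)}\le t)\le1/2$. Since $f(w)=\E_wf(X_{\sigma\wedge t})$, and $f(X_\sigma)=0$ if $\sigma<\tau_{B(w,\delta)}$,
$$
f(w)\le\int_{B(w,\delta)}p(t,w,\cdot)f\,dm+\frac12M(s+2\delta)+t\sup_{y\in B(w,\delta)}\int_{B(y,\delta)^c}J(y,\cdot)f\,dm .
$$
By (A1)--(A3) there is $N=N(\gamma')$ such that
$$
M(s)\le\tfrac12M(s+2\delta)+C(r/\delta)^N\phi_j(r)\Lambda_{z,r}(f).
$$
Choose $\lambda\in(0,1)$ with $\lambda^N>1/2$, and iterate along $s_n=(1-\lambda^n/2)r$. As $f$ is bounded, we get $M(r/2)\lesssim\phi_j(r)\Lambda_{z,r}(f)$. For $Y$ we use $\phi_c$ in place of $\phi$. The term containing $J$ is then absent, and the same argument gives the stated bound.

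(ii) For a small constant $c>0$, the function $j(w):=c/\Psi(z,r\vee d(z,w))$ satisfies $j(w)\le J(y,w)$ for all $y\in B(z,r)$ and $w\neq y$. Moreover $m(j)\lesssim1/\phi_j(r)$. Mark each jump of $X$ from a point $y\in B(z,r)$ to a point $w$ with probability $j(w)/J(y,w)$, independently. Let $T$ be the time of the first marked jump. By the strong Markov property and the L\'evy system formula,
$$
f(x)\ge\E_x[f(X_T);T\le\tau_U]=\E_x[T\wedge\tau_U]\,m(jf).
$$
In the same way $\P_x(T\le\tau_U)=\E_x[T\wedge\tau_U]\,m(j)$. Therefore
$$
\E_x\tau_U\le\E_x[T\wedge\tau_U]+C\phi(r)\P_x(T\le\tau_U)\lesssim\E_x[T\wedge\tau_U],
$$
and (ii) follows.
\end{proof}

We shall also use cut-off functions. Let $0<a<b$ be fixed numbers and $br\le R_0$. By \eqref{e:exit} for $Y$, if $C=C(a,b)$ is large, then $\chi:=1\wedge\big(C\,\E_\cdot[\tau^c_{B(z,br)}]/\phi_c(r)\big)$ belongs to $\F$ and satisfies
\begin{equation}\label{e:cut}
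\chi=1\hbox{ on }B(z,ar),\qquad\chi=0\hbox{ off }B(z,br),\qquad\sE(\chi)\lesssim_{a,b} V(z,r)/\phi_c(r).
\end{equation}
Let $\nu_\chi$ be the $\sE^c$-energy measure of $\chi$, normalized to have mass $\sE^c(\chi)$. It is carried by $\overline{B(z,br)}$. For bounded $f\in\F$, the Leibniz rule and an elementary identity give
\begin{align}
\sE^c(\chi f)&=\sE^c(f,\chi^2f)+\nu_\chi(f^2),\label{e:cac1}\\
\sE^j(\chi f)&=\sE^j(f,\chi^2f)+\frac12\iint f(y)f(w)(\chi(y)-\chi(w))^2J(y,w)\,m(dy)\,m(dw).\label{e:cac2}
\end{align}

\section{Comparison with the diffusion part}\label{S:3}

\begin{prp}\label{P:3}
There is $\rho_0\in(0,1/8)$, depending only on $c_0,\gamma,\gamma'$, with the following property. Let $x\in D$ and $\rho\in(0,\rho_0]$. Suppose that $h\ge0$ vanishes off $D$ and is regular harmonic for $Y$ in $D_{8\rho}(x)$. Then
\begin{equation}\label{e:core}
\om_x^\rho(h)\asymp h(x)+\int_D e_x(d(x,z)\wedge\rho)\,J(x,z)\,h(z)\,m(dz).
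\end{equation}
\end{prp}

\begin{proof}
Denote the integral in \eqref{e:core} by $S_0$, and let $S:=h(x)+S_0$.

\smallskip
\emph{Step 1: reduction.} Let $U=D_{8\rho}(x)$. For $h=H^c_Uf$ with $f\geq 0$ vanishing off $D$, each side of \eqref{e:core} is the integral of $f$ against a finite measure on $D$. Finiteness on the right follows from \eqref{e:gap}, \eqref{e:tail} and \eqref{e:exit}. By regularity of the form, it suffices to compare these measures on non-negative $f\in\F\cap C_c(D)$.

For such $f$, the function $h$ is bounded, has bounded support and belongs to $\F$, and $\sE^c(h,u)=0$ for $u\in\F_U$. By \eqref{e:hk} for $Y$, the continuous functions $\int p^c(t,\cdot,y)h(y)\,m(dy)$ converge to $h$ locally uniformly in $U$ as $t\to0$. So $h$ is continuous in $U$.

\smallskip
\emph{Step 2: decomposition into scales.} For $k\ge0$ put $r_k=2^{-k}\rho$ and
\begin{gather*}
U_k=D_{r_k}(x),\quad V_k=V(x,r_k),\quad a_k=e_x(r_k),\quad v_k=H_{U_k}h,\quad w_k=G_{U_k}\om_x^{r_{k+1}},\\
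M_k=\sup_{B(x,4r_k)}h,\qquad T_k=\int_{B(x,2r_k)^c}J(x,z)h(z)\,m(dz).
\end{gather*}
Then $v_0(x)=\om^\rho_x(h)$. Also $v_k(x)\to h(x)$, since $h$ is bounded and continuous at $x$ and $\tau_{U_k}\to0$. By Lemma \ref{L:3} and the strong Markov property,
\begin{equation}\label{e:w}
0\le w_k\lesssim\frac{a_k}{V_k},\qquad\sE(w_k)\lesssim\frac{a_k^2}{V_k\phi_c(r_k)},\qquad\|w_k\|_1=a_k-a_{k+1}.
\end{equation}
By (F1) and (F2),
$$
\sE(w_k,h)=\sE(w_k,h-v_k)=\om_x^{r_{k+1}}(h-v_k)=v_{k+1}(x)-v_k(x).
$$
Since $\sE^c(w_k,h)=0$, this gives
\begin{equation}\label{e:tel}
v_n(x)=h(x)-\sum_{k\ge n}\sE^j(w_k,h)\quad\hbox{for }n\ge0 .
\end{equation}

As $Y$ has continuous paths, $M_k$ is at most the supremum of $h$ on $\{z:d(x,z)=4r_k\}$, taken to be $0$ if this set is empty. Applying Lemma \ref{L:4}(i) to the balls $B(z,2r_k)$ centered on that set, we get
\begin{equation}\label{e:M}
\frac{M_k}{\phi_j(r_k)}\lesssim\int_{\{2r_k<d(x,z)<6r_k\}}J(x,z)h(z)\,m(dz)\le T_k .
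\end{equation}
These annuli have bounded overlap. Also, for $z\ne x$, the sum of $a_k-a_{k+1}$ over all $k$ with $2r_k\le d(x,z)$ is comparable to $e_x(d(x,z)\wedge\rho)$. Hence
\begin{equation}\label{e:sums}
\sum_{k\ge0}\frac{a_kM_k}{\phi_j(r_k)}\lesssim S_0\qquad\hbox{and}\qquad\sum_{k\ge0}\|w_k\|_1T_k\asymp S_0 .
\end{equation}

\smallskip
\emph{Step 3: small jumps and the upper bound.} Fix $k$ and $\eta\in(0,1]$. For non-negative $u\in\F_{U_k}$ define the gain and loss terms
\begin{align*}
I^+_{k,\eta}(u)&:=\iint_{\{d(z,y)\ge\eta r_k\}}u(z)h(y)J(z,y)\,m(dz)\,m(dy),\\
I^-_{k,\eta}(u)&:=\iint_{\{d(z,y)\ge\eta r_k\}}u(z)h(z)J(z,y)\,m(dz)\,m(dy).
\end{align*}
By symmetry of $J$,
\begin{equation}\label{e:split}
-\sE^j(u,h)=I^+_{k,\eta}(u)-I^-_{k,\eta}(u)-\sE^j_{\eta r_k}(u,h).
\end{equation}
We have $J(z,y)\asymp J(x,y)$ for $z\in B(x,r_k)$ and $y\notin B(x,2r_k)$. Using also \eqref{e:tail} and \eqref{e:M}, we get
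\begin{equation}\label{e:I}
I^+_{k,\eta}(u)\ge I^+_{k,1}(u)\asymp\|u\|_1T_k,\qquad I^-_{k,\eta}(u)\lesssim\frac{\eta^{-\gamma'}}{\phi_j(r_k)}\int uh\,dm .
\end{equation}
Let $\chi$ be as in \eqref{e:cut}, equal to $1$ on $B(x,2r_k)$ and to $0$ off $B(x,3r_k)$. Since $\chi^2h\in\F_U$, \eqref{e:cac1} gives $\sE^c(\chi h)\lesssim M_k^2V_k/\phi_c(r_k)$. Moreover $\sE^j_{\eta r_k}(u,h)=\sE^j_{\eta r_k}(u,\chi h)$. By the Cauchy--Schwarz inequality, \eqref{e:small} and \eqref{e:gap},
\begin{equation}\label{e:sm}
|\sE^j_{\eta r_k}(u,h)|\lesssim\eta^\gamma\,\frac{M_k}{\phi_j(r_k)}\,\big(V_k\phi_c(r_k)\sE(u)\big)^{1/2}.
\end{equation}
For $u=w_k$ the right side is at most $C\eta^\gamma a_kM_k/\phi_j(r_k)$, by \eqref{e:w}. Take $\eta=1$ and discard the loss terms. Then \eqref{e:tel} and \eqref{e:sums}--\eqref{e:sm} yield
\begin{equation}\label{e:up}
v_n(x)\lesssim S\quad\hbox{for all }n\ge0 .
\end{equation}
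The case $n=0$ is the upper bound in \eqref{e:core}.

\smallskip
\emph{Step 4: the loss terms.} We claim that
\begin{equation}\label{e:loss}
\frac1{\phi_j(r_k)}\int w_kh\,dm\lesssim\ee(r_k)^{1/2}S .
\end{equation}
We may assume $M_k>0$. Let $u=(h-v_k)^+\in\F_{U_k}$. By the Markov property of $\sE$ and (F1),
$$
\sE(u)\le\sE(u,h-v_k)=\sE(u,h)=\sE^j(u,h).
$$
Apply \eqref{e:split}--\eqref{e:sm} with $\eta=1$, this time discarding the gain term. Since $h\le M_k$ on $U_k$, the first inequality in \eqref{e:loc} gives
$$
\sE(u)\lesssim\frac{M_k}{\phi_j(r_k)}\big(V_k\phi_c(r_k)\sE(u)\big)^{1/2}.
$$
Using \eqref{e:loc} once more, we obtain $\|u\|_1\lesssim\ee(r_k)V_kM_k$. So by \eqref{e:w},
\begin{equation}\label{e:l1}
\int w_ku\,dm\lesssim\ee(r_k)\,a_kM_k .
\end{equation}

Let $\lambda>0$. Since $v_k$ is non-negative and regular harmonic for $X$ in $U_k$, the process started at $x$ visits $\{v_k>\lambda M_k\}$ before $\tau_{U_k}$ with probability at most $v_k(x)/(\lambda M_k)$. By \eqref{e:exit}, the expected time it spends there before $\tau_{U_k}$ is at most $C\phi_c(r_k)v_k(x)/(\lambda M_k)$. As $w_k\le G_{U_k}(x,\cdot)$, it follows that
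\begin{equation}\label{e:l2}
\int w_k\,(v_k\wedge M_k)\,dm\le\lambda a_kM_k+C\lambda^{-1}\phi_c(r_k)v_k(x).
\end{equation}
On $U_k$ we have $h\le(v_k\wedge M_k)+u$. Add \eqref{e:l1} and \eqref{e:l2} with $\lambda=\ee(r_k)^{1/2}$, and divide by $\phi_j(r_k)$. Then \eqref{e:sums} and \eqref{e:up} give \eqref{e:loss}.

\smallskip
\emph{Step 5: the lower bound.} By \eqref{e:gap}, $\sum_k\ee(r_k)^{1/2}\lesssim\rho^{\gamma/2}$. Combining \eqref{e:tel}, \eqref{e:sums}--\eqref{e:sm} and \eqref{e:loss}, we find constants $c_1\in(0,1)$ and $C_1$, independent of $\eta$ and $\rho$, such that
$$
\om^\rho_x(h)\ge h(x)+c_1S_0-C_1\eta^\gamma S_0-C_1\eta^{-\gamma'}\rho^{\gamma/2}S .
$$
Choose $\eta$ with $C_1\eta^\gamma\le c_1/2$, and then $\rho_0$ with $C_1\eta^{-\gamma'}\rho_0^{\gamma/2}\le c_1/4$. This gives $\om^\rho_x(h)\ge c_1S/4$.
\end{proof}

In Sections \ref{S:4} and \ref{S:5} we fix $K:=8\vee(R_0/\rho_0)$ and use the proposition in the following form.

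\begin{cor}\label{C:3}
Let $x\in D$ and $r\in(0,R_0]$. If $h\ge0$ vanishes off $D_{64r}(x)$ and is regular harmonic for $Y$ in $D_r(x)$, then $\om_x^{r/K}(h)\asymp\mu_x(h)$.
\end{cor}

\begin{proof}
Take $\rho=r/K$ in Proposition \ref{P:3}, and note that $e_x(s\wedge\rho)\asymp e_x(s)$ for $s\le64r$.
\end{proof}

\section{Green function estimates}\label{S:4}

\begin{proof}[Proof of Theorem \ref{T2}]
The right side of \eqref{e:vol} equals $G^c_{D_r(x)}(\mu_x,m)$. We prove that
\begin{equation}\label{e:vol2}
G^c_{D_r(x)}(\mu_x,m)\asymp e_x(r)\quad\hbox{for }r\in(0,R_0].
\end{equation}
Let $r_k=2^{-k}r$, $U_k=D_{r_k}(x)$ and $\om_k=\om_x^{r_{k+1}/K}$. The functions
$$
f_k:=G_{U_k}m-G_{U_{k+1}}m\qquad\hbox{and}\qquad h_k:=G^c_{U_k}m-G^c_{U_{k+1}}m
$$
are non-negative and vanish off $U_k$. They are regular harmonic in $U_{k+1}$, for $X$ and for $Y$ respectively. Thus $\om_k(f_k)=f_k(x)=e_x(r_k)-e_x(r_{k+1})$, and $\om_k(h_k)\asymp\mu_x(h_k)$ by Corollary \ref{C:3}. Since $\|m\|_{U_k}^2\lesssim V(x,r_k)\phi(r_k)$, Lemma \ref{L:2} and \eqref{e:en} give
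$$
|\om_k(f_k)-\om_k(h_k)|\lesssim\ee(r_k)e_x(r_k).
$$
Note that $\sum_kh_k=G^c_{U_0}m$. So the sum $\Sigma:=\sum_k\om_k(h_k)$ satisfies
$$
\Sigma\asymp G^c_{U_0}(\mu_x,m)\qquad\hbox{and}\qquad|e_x(r)-\Sigma|\lesssim\ee(r)e_x(r).
$$
This proves the upper bound in \eqref{e:vol2} for all $r\le R_0$, and the lower bound for $r\le r_*$, where $r_*$ is a small constant. The lower bound extends to $r\in(r_*,R_0]$, because the left side of \eqref{e:vol2} increases with $r$ and $e_x(r)\lesssim e_x(r_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $s=d(x,y)$. Choose $N\in\mathbb Z$ with $r_0:=2^{-N}L\in[4s,8s)$. For $k\ge0$ put $r_k=2^kr_0$ and $U_k=D_{r_k}(x)$. Let
$$
q_k:=\frac{e_x(r_k)e_y(r_k)}{\Psi(x,r_k)},\qquad Q:=\sum_{k\ge0}q_k .
$$
Then $Q$ is comparable to the second term in \eqref{e:main}. Define
$$
\Gamma_k(\cdot,w):=H_{U_k}[G_{U_{k+1}}(\cdot,w)],
$$
and define $\Gamma^c_k$ in the same way for $Y$. By (F3), outside a polar subset of $\partial U_k$ the kernel $\Gamma_k$ is symmetric and $G_{U_{k+1}}=G_{U_k}+\Gamma_k$. None of the measures below charges that polar set. So $\Gamma_k$ may be treated as regular harmonic for $X$ in $U_k$ in each variable, and likewise $\Gamma_k^c$ for $Y$. Since $G_{U_k}\uparrow G_D$,
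\begin{equation}\label{e:dec}
G_D(x,y)=G_{U_0}(x,y)+\sum_{k\ge0}\Gamma_k(x,y).
\end{equation}

\smallskip
\emph{Step 1: the terms $\Gamma_k$.} Let $\om_x=\om_x^{r_k/(2K)}$ and $\om_y=\om_y^{r_k/(2K)}$. Both $D_{r_k/2}(x)$ and $D_{r_k/2}(y)$ are contained in $U_k$, so $\Gamma_k(x,y)=\Gamma_k(\om_x,\om_y)$. By \eqref{e:en},
\begin{equation}\label{e:G1}
\Gamma_k(x,y)\le\|\om_x\|_{U_{k+1}}\|\om_y\|_{U_{k+1}}\lesssim q_k\,\phi_j(r_k)/\phi(r_k).
\end{equation}
In particular $\Gamma_k(x,y)\lesssim q_k$ for $k\ge N$, since then $r_k\ge1$.

Now let $0\le k<N$. Lemma \ref{L:2}, applied to $U_k$ and $U_{k+1}$, and the second inequality in \eqref{e:G1} give
$$
|\Gamma_k(\om_x,\om_y)-\Gamma^c_k(\om_x,\om_y)|\lesssim q_k .
$$
Apply Corollary \ref{C:3} with $r=r_k/2$, first at $x$ to the function $\Gamma^c_k\om_y$ and then at $y$ to the function $\Gamma^c_k\mu_x$. We get $\Gamma^c_k(\om_x,\om_y)\asymp\Gamma^c_k(\mu_x,\om_y)\asymp\Gamma^c_k(\mu_x,\mu_y)$. Therefore
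\begin{equation}\label{e:G2}
\Gamma_k(x,y)+q_k\asymp\Gamma^c_k(\mu_x,\mu_y)+q_k\quad\hbox{for }0\le k<N .
\end{equation}

\smallskip
\emph{Step 2: the term $G_{U_0}$.} In this step let $U=U_0$, $r=s/4$, $\om_x=\om_x^{r/K}$ and $\om_y=\om_y^{r/K}$. Using (F3) in each variable, we have
$$
G_U(x,y)=G_U(\om_x,\om_y)+\int G_{D_{r/K}(y)}(y,z)\,\om_x(dz).
$$
By \eqref{e:iw} the last integral is comparable to $q_0$. By \eqref{e:en}, $\|\om_x\|_U\|\om_y\|_U\lesssim q_0\phi_j(r_0)/\phi(r_0)$. Hence
\begin{equation}\label{e:G3}
q_0\lesssim G_U(x,y)\lesssim q_0\,\phi_j(r_0)/\phi(r_0).
\end{equation}

Suppose that $s<2L$, so that $U\subset D_{9s}(x)\cap D_{9s}(y)$ with $9s\le R_0$. Write $a\approx b$ if $a+q_0\asymp b+q_0$. By Lemma \ref{L:2}, $G_U(x,y)\approx G^c_U(\om_x,\om_y)$. Let $\om_y'$ be the restriction of $\om_y$ to $B(x,r)^c$, and $\mu_x'$ the restriction of $\mu_x$ to $B(y,r)^c$. By \eqref{e:iw} and \eqref{e:mu},
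$$
\om_y-\om_y'\lesssim\frac{e_y(s)}{\Psi(x,s)}\,m\qquad\hbox{and}\qquad\mu_x-\mu_x'\lesssim\frac{e_x(s)}{\Psi(x,s)}\,m .
$$
By Lemma \ref{L:2}, \eqref{e:en} and \eqref{e:vol2}, $G^c_U(\om_z+\mu_z,m)\lesssim e_z(s)$ for $z\in\{x,y\}$. So in the chain below, adding or removing a prime changes the energy by at most $Cq_0$. By (F3), $G^c_U\om'_y$ is regular harmonic for $Y$ in $D_r(x)$, and so is $G^c_U\mu_x'$ in $D_r(y)$. Corollary \ref{C:3} applies to these two functions and gives
\begin{align*}
G^c_U(\om_x,\om_y)&\approx G^c_U(\om_x,\om_y')\asymp G^c_U(\mu_x,\om_y')\approx G^c_U(\mu_x,\om_y)\\
&\approx G^c_U(\mu_x',\om_y)\asymp G^c_U(\mu_x',\mu_y)\approx G^c_U(\mu_x,\mu_y).
\end{align*}
Thus
\begin{equation}\label{e:G4}
G_{U_0}(x,y)+q_0\asymp G^c_{U_0}(\mu_x,\mu_y)+q_0\quad\hbox{if }s<2L .
\end{equation}

\smallskip
\emph{Step 3: $G_D(x,y)\gtrsim Q$.} Let $a_k=\E_x\tau_{U_k}$ and $b_k=\E_y\tau_{U_k}$. Then $a_k=e_x(r_k)$ and $b_k\asymp e_y(r_k)$. The function $\Gamma_k(\cdot,y)$ vanishes off $B(x,2r_k)$ and has integral $b_{k+1}-b_k$. By Lemma \ref{L:4}(ii),
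$$
\Gamma_k(x,y)\gtrsim a_k(b_{k+1}-b_k)/\Psi(x,r_k).
$$
The same argument in the second variable gives $\Gamma_k(x,y)\gtrsim b_k(a_{k+1}-a_k)/\Psi(x,r_k)$. Since $b_{k+1}\lesssim b_k$, it follows that
$$
\Gamma_k(x,y)\gtrsim(a_{k+1}b_{k+1}-a_kb_k)/\Psi(x,r_k).
$$
By (A1), $\sum_{i\ge k}\Psi(x,r_i)^{-1}\lesssim\Psi(x,r_k)^{-1}$. Summation by parts, \eqref{e:G3} and \eqref{e:dec} now give
$$
Q\asymp\sum_{k\ge0}\frac{a_kb_k}{\Psi(x,r_k)}\lesssim\frac{a_0b_0}{\Psi(x,r_0)}+\sum_{k\ge0}\frac{a_{k+1}b_{k+1}-a_kb_k}{\Psi(x,r_k)}\lesssim G_D(x,y).
$$

\smallskip
\emph{Step 4: conclusion.} Suppose $N\ge0$. Then $U_N=D_L(x)$ and $s<2L$. By \eqref{e:dec} and Steps 1--3,
\begin{align*}
G_D(x,y)\asymp G_D(x,y)+Q&\asymp G^c_{U_0}(\mu_x,\mu_y)+\sum_{0\le k<N}\Gamma^c_k(\mu_x,\mu_y)+Q\\
&=G^c_{D_L(x)}(\mu_x,\mu_y)+Q .
\end{align*}
This is \eqref{e:main}.

Suppose $N<0$. Then $r_0>L$, so \eqref{e:G1}, \eqref{e:G3} and Step 3 give $G_D(x,y)\asymp Q$. It remains to show that $G^c_{D_L(x)}(\mu_x,\mu_y)\lesssim q_0$. If $s<2L$, this follows from \eqref{e:G3} and \eqref{e:G4}, since $D_L(x)\subset U_0$. If $s\ge2L$, then $\mu_y\lesssim e_y(s)\Psi(x,s)^{-1}m$ on $B(x,L)$, and it follows from \eqref{e:vol2}.

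The last assertion of the theorem holds because $\mu_x\ge\delta_x$ and $\mu_y\ge\delta_y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
In this proof the constants may also depend on $\alpha$ and $\beta$. For $r\le1/2$ let $A(r)$ be the right side of \eqref{e:rec} with $e_x$ in place of $\bar e_x$. By \eqref{e:tail} and \eqref{e:exit}, the region $d(x,z)\ge r^\theta$ contributes at most $Cr^{\beta-\theta\alpha}e_x(r)$ to the integral in \eqref{e:vol}. Since $\theta\alpha<\beta$, Theorem \ref{T2} gives $e_x(r)\asymp A(r)$ for $r$ below a small constant. This extends to all $r\le1/2$, because $A$ is increasing, $A\lesssim e_x$, and $e_x$ is doubling.

Let $s_0=d_D(x)\wedge\frac12$ and $s_{n+1}=s_n^{1/\theta}\wedge\frac12$. By \eqref{e:exit}, $e_x\asymp\bar e_x$ on $(0,s_0]$. Comparing $A(r)$ with \eqref{e:rec}, we obtain by induction
$$
C^{-n-1}\le e_x/\bar e_x\le C^{n+1}\quad\hbox{on }(0,s_n].
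$$
The first $n$ with $s_n=1/2$ satisfies $\theta^n\lesssim\ell(x)$, and so $C^{n}\lesssim\ell(x)^\kappa$ with $\kappa=\log C/\log\theta$. For $r>1/2$ we have $e_x(r)\asymp e_x(1/2)$, because $\diam D<L$. Hence $\ell(x)^{-\kappa}\lesssim e_x/\bar e_x\lesssim\ell(x)^\kappa$ on $(0,\infty)$. The corollary now follows from Theorem \ref{T1}.
\end{proof}

\section{Boundary Harnack principle}\label{S:5}

\begin{proof}[Proof of Theorem \ref{T3}]
Write $B_a=B(z,aR)$, $U=D\cap B_{1/2}$, $W=D\cap B_{0.9}$ and $V=V(z,R)$. Fix $x\in D\cap B_{1/4}$.

The function $f$ vanishes off the open set $O:=D\cup\{w:d(z,w)>0.95R\}$, and $f=H_Wf$. If $f=H_Wf_0$ with $f_0\ge0$ vanishing off $O$, then each of $f(x)$, $\mu_x(h)$ and $\Lambda:=\Lambda_{z,R}(f)$ is the integral of $f_0$ against a finite measure on $O$. So we may assume that $f=H_Wf_0$ with $0\le f_0\in\F\cap C_c(O)$. Then $f$ is a bounded element of $\F$, it vanishes on $B_{0.95}\setminus D$, and $\sE(f,u)=0$ for $u\in\F_W$. By Lemma \ref{L:4},
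\begin{equation}\label{e:b1}
M:=\sup_{B_{0.8}}f\lesssim\phi_j(R)\Lambda\qquad\hbox{and}\qquad f(x)\gtrsim e_x(R)\Lambda .
\end{equation}
Let $\chi$ be as in \eqref{e:cut}, equal to $1$ on $B_{0.6}$ and to $0$ off $B_{0.7}$. Since $\chi^2f\in\F_W$, adding \eqref{e:cac1} and \eqref{e:cac2} gives
\begin{equation}\label{e:b2}
\sE(\chi f)\lesssim M^2\sE(\chi)+MV\Lambda\lesssim\phi_j(R)^2\Lambda^2\,V/\phi_c(R).
\end{equation}

Let $u:=f-H^c_Uf\in\F_U$. Then
$$
\sE^c(u)=\sE^c(f,u)=-\sE^j(\chi f,u)-\sE^j((1-\chi)f,u).
$$
By \eqref{e:loc}, $|\sE^j(\chi f,u)|\lesssim\ee(R)\sE(\chi f)^{1/2}\sE^c(u)^{1/2}$. Since $(1-\chi)f$ vanishes on $B_{0.6}$ and $u$ vanishes off $B_{1/2}$, we have $|\sE^j((1-\chi)f,u)|\lesssim\Lambda\|u\|_1$. By \eqref{e:b2} and \eqref{e:loc}, both terms are at most $C\Lambda(V\phi_c(R)\sE^c(u))^{1/2}$. Hence
$$
\sE(u)\lesssim\sE^c(u)\lesssim V\phi_c(R)\Lambda^2 .
$$
Let $\rho=R/(4K)$, $\om=\om_x^\rho$ and $\sigma=\tau_{D_\rho(x)}$. By (F2) and \eqref{e:en},
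$$
|\om(u)|\le\|\om\|_U\,\sE(u)^{1/2}\lesssim e_x(R)\Lambda .
$$
Since $Y$ has continuous paths, $0\le H^c_Uf-h\le f\1_{B_{0.9}^c}$. By the L\'evy system formula, $\E_x[f(X_\sigma);X_\sigma\notin B_{0.9}]\lesssim e_x(R)\Lambda$. Now $f(x)=\E_xf(X_\sigma)$ and $f=u+h+(H^c_Uf-h)$, where $u$ and $h$ vanish off $D$. Therefore
$$
|f(x)-\om(h)|\lesssim e_x(R)\Lambda .
$$
Together with \eqref{e:b1}, this gives $f(x)\asymp\om(h)+e_x(R)\Lambda$. Corollary \ref{C:3} with $r=R/4$ gives $\om(h)\asymp\mu_x(h)$, and \eqref{e:bhp} follows.

Finally, $h\le M$ on $B_{0.8}$ and $h\le f$ off $B_{0.8}$. By \eqref{e:iw}, \eqref{e:ed} and \eqref{e:b1},
$$
\mu_x(h)\lesssim\om(h)\lesssim M\om(D)+e_x(R)\Lambda\lesssim\ee(R)^{-1}e_x(R)\Lambda .
$$
This completes the proof.
\end{proof}

\section{Examples}\label{S:6}

\subsection{Measurable coefficients and fractals}

\begin{exa}\label{E:1}
Assumptions (A1)--(A3) hold in the following cases. Thus all results of Section 1 apply to them.
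\begin{enumerate}
\item[(i)] Let $\sX=\R^n$ and $\sE^c(f)=\int A(x)\nabla f\cdot\nabla f\,dx$, where $A$ is symmetric, measurable, bounded and uniformly elliptic. Let $J$ be any symmetric measurable kernel comparable to $|x-y|^{-n-\alpha}$, with $\alpha\in(0,2)$. Here $\phi_c(r)=r^2$ and $\phi_j(r)=r^\alpha$. The heat kernel estimates are in \cite{Ar} for $Y$ and in \cite{CK} for $X$.
\item[(ii)] Let $\sX$ be an unbounded Ahlfors $n$-regular space, and let $Y$ have two-sided sub-Gaussian heat kernel estimates with walk dimension $\beta$. Brownian motion on the unbounded Sierpi\'nski gasket \cite{BP} is an example. Let $J$ be symmetric, measurable and comparable to $d(x,y)^{-n-\alpha}$, with $\alpha\in(0,\beta)$. By \cite[Example 7.2]{CKW}, $X$ satisfies ${\rm HK}(\phi_c,\phi_j)$ with $\phi_c(r)=r^\beta$ and $\phi_j(r)=r^\alpha$.
\end{enumerate}
\end{exa}

If the diffusion is killed fast enough near $D^c$, then $X$ can be eliminated from \eqref{e:main} without any logarithm. In the rest of this section, constants may depend on the data of the example.

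\begin{exa}\label{E:2}
In Example \ref{E:1}(i), let $Y$ be Brownian motion. Let $D$ be bounded, and suppose that for some $p>\alpha$,
$$
\E_z\tau^c_{D_r(z)}\lesssim r^{2-p}d_D(z)^p\quad\hbox{for }z\in D\hbox{ and }r\ge d_D(z).
$$
This holds for all convex domains if $\alpha<1$. By Beurling's estimate, it holds for all simply connected planar domains if $\alpha<1/2$.

Consider the integral in \eqref{e:vol}. On $\{|z-x|<d_D(x)\wedge r\}$ we have $e_x(|z-x|)J(x,z)\lesssim|z-x|^{2-n-\alpha}$. By superharmonicity of $z\mapsto\E_z\tau^c_{D_r(x)}$, this region contributes at most $C\,\E_x\tau^c_{D_r(x)}$. On the remaining region $d_D(z)\le2|z-x|$, so that region contributes at most $Cr^{2-\alpha}e_x(r)$. This can be absorbed for small $r$. By doubling and the boundedness of $D$, we get $e_x(r)\asymp\E_x\tau^c_{D_r(x)}$ for all $r>0$. Hence \eqref{e:main} holds with Brownian exit times in place of $e_x$ and $e_y$.
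\end{exa}

\subsection{Sets in which many jumps matter}

Let $n\ge3$ and $\alpha\in(0,2)$. For $a\in(0,1]$, let $X^a$ be the L\'evy process in $\R^n$ generated by $\Delta+a\Delta^{\alpha/2}$, and let $G^a_D$ be its Green function in $D$. Write $B_r=B(0,r)$. By \cite[Theorem 1.1]{CKSV1} and scaling,
\begin{equation}\label{e:ball}
G^a_{B_r}(z,w)\asymp|z-w|^{2-n}\Big(1\wedge\frac{(r-|z|)(r-|w|)}{|z-w|^2}\Big)\quad\hbox{for }z,w\in B_r,
\end{equation}
uniformly in $a,r\in(0,1]$. By the L\'evy system formula, again uniformly in $a$ and $r$,
\begin{equation}\label{e:over}
\P_z\big(|X^a_{\tau_{B_r}}|>r\big)\lesssim a\int_{B_r}G^a_{B_r}(z,w)(r-|w|)^{-\alpha}\,dw\lesssim ar^{2-\alpha}\quad\hbox{for }z\in B_r .
\end{equation}

\begin{exa}\label{E:3}
Take $a=1$, $D=B_1\setminus\partial B_s$, $x=0$ and $|y|=r\le1/4$, where $s\le(r/6)\wedge r^{2/\alpha}$. Then $G^c_D(0,y)=0$. The measure $\mu_0$ gives mass at least $cs^{2-\alpha}$ to $B_{3s}\setminus B_{2s}$, and on this set $G^c_D(\cdot,y)\gtrsim r^{2-n}$. So $G_D(0,y)\gtrsim s^{2-\alpha}r^{2-n}$ by Theorem \ref{T1}. On the other hand, \eqref{e:over} gives $e_0(\rho)\lesssim s^{2-\alpha}(\rho\wedge1)^2$ for $\rho\ge r$. Hence the second term in \eqref{e:main} is at most
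$$
Cs^{2-\alpha}\int_r^\infty(\rho\wedge1)^4\rho^{-n-\alpha-1}\,d\rho=s^{2-\alpha}\,o(r^{2-n})\quad\hbox{as }r\to0 .
$$
Thus \eqref{e:main} fails if $\mu_x$ and $\mu_y$ are replaced by $\delta_x$ and $\delta_y$.
\end{exa}

\begin{prp}\label{P:6}
There are $a\in(0,1)$, $\kappa_0>0$, a bounded open set $D\subset\R^n$, a point $y\in D$ and points $x_k\in D$ with $d_D(x_k)\to0$ such that
$$
G^1_D(x_k,y)\gtrsim\ell(x_k)^{\kappa_0}\,G^a_D(x_k,y).
$$
\end{prp}

\begin{proof}
Choose $b>2$ so large that $\xi:=2-\alpha/b-(2-\alpha)b/(b-1)>0$. Let $M\ge2$ be a large constant, $r_0=1/(4M)$ and $r_{k+1}=r_k^b$. Then $4Mr_{k+1}\le r_k$. Define
$$
D:=B_{r_0}\setminus\Big(\{0\}\cup\bigcup_{k\ge1}\partial B_{r_k}\Big),\qquad\Pi_k:=\prod_{i=1}^kr_i^{2-\alpha}\ge r_k^{(2-\alpha)b/(b-1)} .
$$

Let $u_k$ be the supremum over $z\in B_{r_k}$ of the mean exit time of $X^a$ from $D$, started at $z$. On leaving $B_{r_k}$, the process remains in $D$ only if it jumps across $\partial B_{r_k}$. For $k\ge1$, it lands outside $B_{r_{k-1}}$ with probability at most $Cr_k^2r_{k-1}^{-\alpha}$. By \eqref{e:ball} and \eqref{e:over}, there is $C_1\ge1$ independent of $a$ and $k$ such that
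$$
u_k\le C_1ar_k^{2-\alpha}u_{k-1}+C_1r_k^{2-\alpha/b}.
$$
Hence $u_k/\Pi_k\le C_1a\,u_{k-1}/\Pi_{k-1}+C_1r_k^\xi$. Since $\sum_kr_k^\xi(C_1a)^{-k}<\infty$, we get
\begin{equation}\label{e:uk}
u_k\le C(a)\,(C_1a)^k\,\Pi_k .
\end{equation}

Let $A_k=\{Mr_{k+1}<|z|<2Mr_{k+1}\}$. Let $v_k$ be the infimum over $z\in A_k$ of the mean exit time of $X^1$ from $D$, started at $z$. From $z\in A_k$, the process $X^1$ hits $\overline{B_{r_{k+1}}}$ before leaving $B_{r_k}$ with probability at most
$$
G^1_{B_{r_k}}(z,0)\Big/\inf_{|w|\le r_{k+1}}G^1_{B_{r_k}}(w,0)\le C(n,\alpha)M^{2-n}.
$$
So by \eqref{e:ball}, for $M$ large, the mean exit time of $X^1$ from $B_{r_k}\setminus\overline{B_{r_{k+1}}}$ is at least $cr_k^2$ on $A_k$. In particular $v_0>0$. For $k\ge1$, the L\'evy system formula shows that $X^1$ leaves this annulus by a jump into $A_{k-1}$ with probability at least $c_1r_k^{2-\alpha}$, where $c_1\in(0,1)$ does not depend on $k$. Thus $v_k\ge c_1^k\,\Pi_k\,v_0$.

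Take $a=c_1/(2C_1)$, $y\in A_0$ and $x_k\in A_k$ for $k\ge3$. By \eqref{e:uk}, $v_k\gtrsim2^ku_k$. The functions $G^1_D(\cdot,y)$ and $G^a_D(\cdot,y)$ vanish off $D$ and are regular harmonic in $D\cap B_{r_1}$ for the respective processes. By Theorem \ref{T3} with $z=0$ and $R=r_1$, and by \eqref{e:ed}, each of them is comparable on $D\cap B_{r_1/4}$ to the corresponding mean exit time from $D$. Therefore $G^1_D(x_k,y)\gtrsim2^kG^a_D(x_k,y)$. Since $\ell(x_k)\asymp b^k$, the proposition holds with $\kappa_0=\log2/\log b$.
\end{proof}

\end{document}
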